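\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bel}{\mathbf B}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\BMO}{{\rm BMO}}
\newcommand{\BLO}{{\rm BLO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{known}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp constants for BLO and $A_1$ in every dimension]
{Sharp John--Nirenberg and reverse H\"older inequalities for BLO and $A_1$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp exponents in the John--Nirenberg inequality for functions of
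bounded lower oscillation and in the reverse H\"older inequality for $A_1$
weights, both defined by Euclidean balls in $\R^n$. They do not depend on $n$.
For periodic functions the whole Bellman function is independent of $n$. The
proof rests on an exact form of the Whitney decomposition, which also gives the
best lower $L^p$ bound for the uncentered maximal operator.
\end{abstract}

\maketitle

\section{Introduction}

The Bellman function method finds sharp constants by induction. A set is split
into smaller sets of the same kind, and a suitable function of the averages is
shown to decrease at each step. The older method of Riesz's rising sun
lemma~\cite{R} also relies on partitions. Intervals can be split at any point,
and the one-dimensional theory is very complete. A Euclidean ball in $\R^n$,
$n\ge2$, cannot be split into finitely many smaller balls. The covering lemmas
used instead lose a constant factor, and in self-improving inequalities this
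factor enters the exponent. In this paper we give a decomposition into balls
that loses nothing.

We write $|E|$ for the Lebesgue measure of $E$ and $\av\vf E$ for the average of
$\vf$ over $E$. The letter $B$ denotes an open Euclidean ball, and the infimum
of a function is always the essential one. The model self-improving inequality
is the following result of~\cite{JN}.

\begin{known}[John, Nirenberg]
There are $c_1,c_2>0$, depending only on $n$, such that for every
$\vf\in\BMO(\R^n)$, every ball $B$, and every $\lambda\ge0$,
\begin{equation}\label{JN}
\frac1{|B|}\big|\{y\in B\colon|\vf(y)-\av\vf B|\ge\lambda\}\big|
\le c_1e^{-c_2\lambda/\|\vf\|_{\BMO}}.
\end{equation}
\end{known}

On an interval the best constants are known. For the $L^1$-based norm they are
due to Korenovskii~\cite{K} and Lerner~\cite{L13}. For the $L^2$-based norm,
Slavin and Vasyunin~\cite{SV} treated the integral form of~\eqref{JN}, and
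Vasyunin and Volberg~\cite{VV} computed the Bellman function of the weak form.
In several variables there are sharp results for the families that can be split,
namely rectangles~\cite{Kbook,KLS} and dyadic cubes~\cite{SVtrees}. For all
cubes and for balls there are lower bounds for $c_2$ of order $n^{-1/2}$;
see~\cite{W,BDG} and~\cite{SlZ}.

We consider the one-sided versions of $\BMO$ and of the Muckenhoupt condition.
These are the class $\BLO$ of Coifman and Rochberg~\cite{CR} and the class
$A_1$, defined by the finiteness of
\begin{equation}\label{classes}
\|\vf\|_{\BLO_p}=\sup_B\av{(\vf-\inf_B\vf)^p}B^{1/p},
\qquad
[w]_{A_1}=\sup_B\frac{\av wB}{\inf_Bw}.
\end{equation}
Here $1\le p<\infty$, and we omit the index when $p=1$. For functions on an
interval the suprema are taken over its subintervals. In that case the following
is known.

\begin{known}[dimension one]
If $\|\vf\|_{\BMO}$ is replaced by $\|\vf\|_{\BLO}$ in~\eqref{JN}, the best
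exponent is $c_2=1$. A weight with $[w]_{A_1}\le c$ satisfies the reverse
H\"older inequality with every exponent $r<c/(c-1)$, and this range is sharp.
\end{known}

For the first statement see Korenovskii~\cite{Kbook}, Os\c ekowski~\cite{O}, and
Zhang~\cite{Zh}. The second is due to Bojarski, Sbordone, and Wik~\cite{BSW}.
Kinnunen~\cite{Ki} extended it to the $A_1$ class defined by rectangles, and
Melas~\cite{M} found the sharp exponent for dyadic cubes, which depends on $n$;
see also~\cite{PR}. To our knowledge, neither exponent has been determined for
balls or for cubes in any dimension $n\ge2$. The obstruction is discussed
in~\cite{Zh}.

We prove that for balls both exponents keep their one-dimensional values in
every dimension, and that the weak-type estimates at the critical exponents
hold. For periodic functions we prove more: the possible distributions are those
that occur on an interval, up to an arbitrarily small change of the
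quantities~\eqref{classes}. The main tool is the identity
$$
\one_\Omega=\int_\Omega\one_{B(x,\,\dist(x,\partial\Omega))}\,d\nu(x),
$$
where $\Omega$ is any open set containing no half-space and $\nu$ is an explicit
\emph{positive} measure. As in the Whitney decomposition, each piece lies in
$\Omega$ and carries information from the complement. Here the pieces touch the
complement, and the multiplicity of the covering is exactly one.

The identity also settles a problem on the uncentered maximal operator $M$ over
balls. Lerner~\cite{L10} proved that $\|Mf\|_p\ge(\frac p{p-1})^{1/p}\|f\|_p$ on
the line and raised the question of such a bound in $\R^n$. Ivanisvili, Jaye,
and Nazarov~\cite{IJN} obtained a constant greater than one that depends on $n$,
and obtained Lerner's constant for the maximal operator over parallelepipeds. We
show that Lerner's constant is valid and sharp for balls in every dimension.

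Our method does not give the sharp constants for $\BMO$ itself, and it does not
apply to cubes. The reasons are explained in the last section.

\section{Definitions and main results}

\subsection{Bellman functions}
We begin with functions on the torus $\T^n=\R^n/\Z^n$. We regard them as periodic
functions on $\R^n$, and the suprema in~\eqref{classes} are still taken over all
balls in $\R^n$. The measure of a periodic set, and the integral of a periodic
function over such a set, are computed on one period.

For $x=(x_1,x_2)$ and $\ve>0$ the set of test functions is
$$
S_\ve(x)=\big\{\vf\in L^1(\T^n)\colon
\av\vf{\T^n}=x_1,\ \inf\vf=x_2,\ \|\vf\|_{\BLO}\le\ve\big\}.
$$
Large balls show that $0\le x_1-x_2\le\ve$ whenever this set is nonempty. On the
strip $0\le x_1-x_2<\ve$ we define
$$
\Bel_n(x;\lambda,\ve)=\sup\big\{|\{\vf\ge\lambda\}|\colon\vf\in S_\ve(x)\big\}.
$$

\begin{theorem}\label{tBel}
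Put $m=x_1-x_2$ and $L=\lambda-x_2$. For every $n\ge1$,
\begin{equation}\label{Bel}
\Bel_n(x;\lambda,\ve)=
\begin{cases}
1,&L\le m,\\[3pt]
m/L,&m<L\le\ve,\\[3pt]
\dfrac m\ve\,e^{1-L/\ve},&L>\ve.
\end{cases}
\end{equation}
\end{theorem}

The right-hand side of~\eqref{Bel} is the bound found for an interval
in~\cite{Zh}.

\begin{cor}
If $\vf$ is periodic and $\|\vf\|_{\BLO}\le\ve$, then for $\lambda\ge0$
$$
|\{\vf-\inf\vf\ge\lambda\}|\le\min\{1,e^{1-\lambda/\ve}\},
\qquad
|\{\vf-\av\vf{\T^n}\ge\lambda\}|\le e^{-\lambda/\ve}.
$$
Both bounds are sharp for every $\lambda$ and every $n$.
\end{cor}

\begin{proof}
Take $L=\lambda$, respectively $L=m+\lambda$, in the right-hand side
of~\eqref{Bel}. In both cases the result is nondecreasing in $m$, and its limit
as $m\to\ve$ is the stated bound. If $m=\ve$, apply the bounds with a larger
$\ve$ and pass to the limit.
\end{proof}

Theorem~\ref{tBel} is a special case of a transference principle. Let $\vf^*$ be
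the nonincreasing right-continuous function on $(0,1)$ that has the same
distribution as $\vf$ on $\T^n$. No absolute value is taken.

\begin{theorem}\label{tTrans}
Let $n\ge1$ and $1\le p<\infty$. For all periodic functions $\vf$ and periodic
weights $w$,
\begin{equation}\label{rearr}
\|\vf^*\|_{\BLO_p(0,1)}\le\|\vf\|_{\BLO_p},
\qquad
[w^*]_{A_1(0,1)}\le[w]_{A_1}.
\end{equation}
In each inequality the left-hand side equals the infimum of the right-hand side
over all periodic functions on $\R^n$ with the given distribution.
\end{theorem}

Thus every estimate for the distribution of a $\BLO_p$ function or an $A_1$
weight on an interval holds on $\T^n$ with the same constants.

\subsection{Functions on the whole space}
Without periodicity we obtain the sharp exponents on every ball.

\begin{theorem}\label{tLoc}
Let $B\subset\R^n$ be a ball and $\lambda>0$.

{\rm(a)} If $\|\vf\|_{\BLO}\le\ve$, then
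$$
\frac1{|B|}\big|\{y\in B\colon|\vf(y)-\av\vf B|\ge\lambda\}\big|
\le C(n)\,e^{-\lambda/\ve}.
$$

{\rm(b)} If $[w]_{A_1}\le c$, where $c>1$, then
$$
\frac1{|B|}\big|\{y\in B\colon w(y)\ge\lambda\av wB\}\big|
\le C(n,c)\,\lambda^{-c/(c-1)}.
$$
The exponents $1/\ve$ and $c/(c-1)$ cannot be increased in any dimension. For
$r>1$, the inequality $\av{w^r}B^{1/r}\le C(n,c,r)\av wB$ holds for all such $w$
and all $B$ if and only if $r<c/(c-1)$.
\end{theorem}

Next, let $Mf(y)=\sup_{B\ni y}\av{|f|}B$.

\begin{theorem}\label{tMax}
For $f\in L^1_{\rm loc}(\R^n)$, $\lambda>0$, and $1<p<\infty$,
\begin{equation}\label{max}
\int_{\{Mf>\lambda\}}|f|\le\lambda\,|\{Mf>\lambda\}|,
\qquad
\|Mf\|_p\ge\Big(\frac p{p-1}\Big)^{1/p}\|f\|_p .
\end{equation}
The constants in both inequalities are sharp for every $n$.
\end{theorem}

The first inequality is Stein's reverse weak-type inequality~\cite{St} without
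its dimensional factor. For recent work on the restricted form of that
inequality see~\cite{L26}.

\subsection{The decomposition}
For an open set $\Omega\ne\R^n$ put
$$
d(x)=\dist(x,\R^n\setminus\Omega),\qquad B_x=B(x,d(x)).
$$
Let $\sigma$ be the area of the unit sphere in $\R^n$, with $\sigma=2$ for $n=1$.

\begin{theorem}\label{tDec}
Let $\Omega\subset\R^n$ be an open set that contains no half-space. Then the
distribution
$$
\nu=-\frac1\sigma\Div\big(d^{\,1-n}\nabla d\big)
$$
is a nonnegative Radon measure on $\Omega$, and
\begin{equation}\label{dec}
\int_\Omega\one_{B_x}(y)\,d\nu(x)=\one_\Omega(y)
\qquad\text{for every }y\in\R^n.
\end{equation}
\end{theorem}

For $n=1$ the measure $\nu$ has a unit mass at the midpoint of each component of
$\Omega$, and~\eqref{dec} is the partition of $\Omega$ into intervals.

\section{Proofs of the theorems}

We first prove Theorem~\ref{tDec} and deduce all the inequalities from it. Then
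we construct test functions showing that they are sharp.

\subsection{Proof of Theorem~\ref{tDec}}
Let $\Phi$ be a function on $(0,\infty)$ with $\Phi'(r)=-\sigma^{-1}r^{1-n}$, so
that $-\Delta\Phi(|\cdot-y|)=\delta_y$. Since $\Phi$ decreases,
$$
\Phi(d(x))=\sup_{q\notin\Omega}\Phi(|x-q|).
$$
This function is locally Lipschitz in $\Omega$ and is a supremum of functions
harmonic in $\Omega$. Hence it is subharmonic, and $\nu=\Delta\Phi(d)$ is a
nonnegative Radon measure.

Almost every $x\in\Omega$ has a unique nearest point $q=q(x)$ in the complement,
and $d(x)\nabla d(x)=x-q$. Therefore, for every Lipschitz function $\zeta$ with
compact support in $\Omega$ and every $y$,
\begin{equation}\label{test}
\int\zeta\,d\nu=\frac1\sigma\int\nabla\zeta\cdot\frac{x-q}{d(x)^n}\,dx,
\qquad
\zeta(y)=-\frac1\sigma\int\nabla\zeta\cdot\frac{x-y}{|x-y|^n}\,dx.
\end{equation}
For smooth $\zeta$ these are the definition of $\nu$ and the property of the
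fundamental solution. The Lipschitz case follows by mollification and dominated
convergence.

If $y\notin\Omega$, both sides of~\eqref{dec} vanish. Fix $y\in\Omega$, put
$\rho=d(y)>0$, and consider
$$
\omega(x)=|x-y|^2-d(x)^2=\sup_{q\notin\Omega}\big(|x-y|^2-|x-q|^2\big).
$$
This is a supremum of affine functions, so it is convex. We have $y\in B_x$
exactly when $\omega(x)<0$, and we must prove that $\nu\{\omega<0\}=1$.

The closed convex set $V=\{\omega\le0\}$ contains $y$. For $x\in V$,
\begin{equation}\label{far}
\rho\le d(x)+|x-y|\le2d(x).
\end{equation}
If $V$ were unbounded, it would contain a ray $y+te$, $t\ge0$, with $|e|=1$. Then
$\Omega$ would contain all the balls $B(y+te,t)$, whose union is a half-space.
Thus $V$ is a compact subset of $\Omega$.

For $0<\delta<\rho^2$ put $\zeta_\delta=\min\{1,(-\omega)_+/\delta\}$. This
function is Lipschitz and supported in $V$. Also $\zeta_\delta(y)=1$, because
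$\omega(y)=-\rho^2$. Since $\nabla\omega=2(q-y)$, we have almost everywhere
$$
\nabla\zeta_\delta=-\frac2\delta\,(q-y)\,\one_{V_\delta},
\qquad V_\delta=\{-\delta<\omega<0\}.
$$
The cosine rule in the triangle with vertices $x,y,q$ gives
$$
-2(q-y)\cdot(x-q)=|q-y|^2-\omega,
\qquad
2(q-y)\cdot(x-y)=|q-y|^2+\omega.
$$
So the two formulas~\eqref{test} become
\begin{align}
\int\zeta_\delta\,d\nu
&=\frac1{\sigma\delta}\int_{V_\delta}\frac{|q-y|^2-\omega}{d^{\,n}}\,dx,
\label{flux1}\\
1&=\frac1{\sigma\delta}\int_{V_\delta}
\frac{|q-y|^2+\omega}{(d^2+\omega)^{n/2}}\,dx.
\label{flux2}
\end{align}
On $V_\delta$ we have $|\omega|<\delta$, $|q-y|\ge\rho$, and, by~\eqref{far},
$d\ge\rho/2$. Hence both integrands are positive, and their ratio tends to $1$
uniformly as $\delta\to0$. It follows that $\int\zeta_\delta\,d\nu\to1$. Since
$\zeta_\delta$ increases to $\one_{\{\omega<0\}}$, the theorem is proved.\qed

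\subsection{The inequalities}
The next lemma takes the place of the rising sun lemma.

\begin{lemma}\label{sun}
Let $u\ge0$ be locally integrable, let $\lambda\ge0$, and let $\Omega$ be an open
set containing no half-space. Suppose that $\av uB\le\lambda$ for every ball $B$
not contained in $\Omega$. Then
\begin{equation}\label{touch}
\av u{B_x}\le\lambda\quad\text{for all }x\in\Omega,
\qquad
u\le\lambda\quad\text{a.e. outside }\Omega,
\end{equation}
and for every measurable set $E$ that contains $\Omega$ up to a null set,
\begin{equation}\label{sunineq}
\int_Eu\le\lambda|E|.
\end{equation}
If $u$, $\Omega$, and $E$ are periodic, then~\eqref{sunineq} holds on $\T^n$.
\end{lemma}

\begin{proof}
The ball $B(x,r)$ is not contained in $\Omega$ if $r>d(x)$. Letting $r$ decrease
to $d(x)$ gives the first part of~\eqref{touch}. The second part follows from
the Lebesgue differentiation theorem. By~\eqref{dec} and Tonelli's theorem,
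$$
\int_\Omega u=\int_\Omega\Big(\int_{B_x}u\Big)d\nu(x)
\le\lambda\int_\Omega|B_x|\,d\nu(x)=\lambda|\Omega|.
$$
Together with the second part of~\eqref{touch}, this proves~\eqref{sunineq}.

In the periodic case $\nu$ is periodic, and $B_{x+k}=B_x+k$ for $k\in\Z^n$. Let
$Q=[0,1)^n$. For a periodic function $v\ge0$, formula~\eqref{dec} gives
$$
\int_{\Omega\cap Q}v
=\sum_{k\in\Z^n}\int_{\Omega\cap Q}\Big(\int_{(B_x+k)\cap Q}v\Big)d\nu(x)
=\int_{\Omega\cap Q}\Big(\int_{B_x}v\Big)d\nu(x).
$$
We use this with $v=u$ and $v=1$ and conclude as before.
\end{proof}

For a function $\vf$ and a number $s$, let $\Omega_s(\vf)$ be the union of all
balls $B$ with $\inf_B\vf>s$. This open set is a countable union of such balls.
Consequently,
\begin{equation}\label{level}
\vf>s\ \text{ a.e. on }\Omega_s(\vf),
\qquad
\inf_B\vf\le s\ \text{ if }B\not\subset\Omega_s(\vf).
\end{equation}

\begin{proof}[Proof of~\eqref{rearr}]
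Let $\|\vf\|_{\BLO_p}=\ve<\infty$. Fix $0<t<1$ and put $s=\vf^*(t)$. Choose a
periodic set $E$ with $|E|=t$ and $\{\vf>s\}\subset E\subset\{\vf\ge s\}$. The
periodic set $\Omega=\Omega_s(\vf)$ lies in $E$ up to a null set. So its
complement is nonempty and periodic, and $\Omega$ contains no half-space.

If $B\not\subset\Omega$, then $(\vf-s)_+\le\vf-\inf_B\vf$ a.e. on $B$
by~\eqref{level}. Thus Lemma~\ref{sun} applies to $u=(\vf-s)_+^p$ and
$\lambda=\ve^p$, and gives
$$
\frac1t\int_0^t\big(\vf^*-\vf^*(t)\big)^p\le\ve^p.
$$
If $[w]_{A_1}=c$, the same argument with $s=w^*(t)$, $u=w$, and $\lambda=cs$
gives $\frac1t\int_0^tw^*\le c\,w^*(t)$. For a nonincreasing function, replacing
an interval $(t',t)$ by $(0,t)$ keeps the infimum and does not decrease the
averages in~\eqref{classes}. The case $t=1$ follows by passing to the limit.
This proves~\eqref{rearr}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{tBel}]
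We may assume $x_2=0$ and $L>m$. Let $\vf\in S_\ve(x)$ and
$F(s)=\int_{\T^n}(\vf-s)_+$. For $s>0$ the set $E=\{\vf>s\}$ has measure less
than one. Lemma~\ref{sun}, applied as above, gives $F(s)\le\ve|E|$. Hence
$F\le-\ve F'$ almost everywhere, and $F(s)\le me^{-s/\ve}$. Now use
$$
|\{\vf\ge L\}|\le\frac{F(s)}{L-s}
\qquad\text{with } s=(L-\ve)_+ .\qedhere
$$
\end{proof}

\begin{proof}[Proof of~\eqref{max}]
The set $\Omega=\{Mf>\lambda\}$ is open. If its measure is infinite, the first
inequality is trivial. Otherwise $\Omega$ contains no half-space, and
Lemma~\ref{sun} applies to $u=|f|$. Multiplying the first inequality by
$p\lambda^{p-2}$ and integrating in $\lambda$, we obtain
$$
\int(Mf)^p\ge\frac p{p-1}\int|f|\,(Mf)^{p-1}\ge\frac p{p-1}\int|f|^p.\qedhere
$$
\end{proof}

\begin{proof}[Proof of the estimates in Theorem~\ref{tLoc}]
We localize by means of a slowly varying weight. The balls inscribed in a high
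level set are small, so the weight is almost constant on each of them.

We may take $B=B(0,1)$. In case (a), normalize so that $\ve=1$ and
$\inf_B\vf=0$, and put $\kappa(s)=1$. In case (b), normalize so that
$\inf_Bw=1$, and put $\vf=w-1$ and $\kappa(s)=(c-1)(1+s)$. In both cases, for
$s\ge0$ and every ball $B'$,
\begin{equation}\label{kappa}
\inf_{B'}\vf\le s
\quad\Longrightarrow\quad
\av{(\vf-s)_+}{B'}\le\av\vf{B'}-\inf_{B'}\vf\le\kappa(s).
\end{equation}
In particular,
\begin{equation}\label{big}
\av{\vf_+}{B(0,R)}\le\kappa(0),\qquad R\ge1.
\end{equation}
The constants below depend only on $n$ in case (a), and only on $n$ and $c$ in
case (b).

There is a function $\eta$, decreasing to zero, such that for $R\ge1$ and
$s\ge1$
\begin{equation}\label{eta}
\frac{|\{\vf>s\}\cap B(0,R)|}{|B(0,R)|}\le\eta(s)^n,
\qquad\text{and}\qquad
\int_1^\infty\frac{\eta(t)}{\kappa(t)}\,dt<\infty.
\end{equation}
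In case (b), \eqref{big} allows us to take $\eta(s)=((c-1)/s)^{1/n}$. In case
(a), the mean oscillation of $\vf$ on any ball is at most $2$. So~\eqref{big}
and the classical inequality~\eqref{JN} allow us to take $\eta(s)=Ce^{-s/C}$.

Fix $s_0\ge1$ with $\eta(s_0)\le1/4$. Let $s\ge s_0$ and $\Omega=\Omega_s(\vf)$.
If $B(x,r)\subset\Omega$, then~\eqref{level} and~\eqref{eta} give
\begin{equation}\label{small}
r\le\eta(s)R,\qquad\text{where } R=1+|x|+r.
\end{equation}
A half-space contains balls with $r/R$ arbitrarily close to $1/2$, so $\Omega$
contains no half-space. By~\eqref{kappa}, Lemma~\ref{sun} applies to
$u=(\vf-s)_+$ and $\lambda=\kappa(s)$.

Put
$$
W(y)=(1+|y|)^{-n-1},\qquad F(s)=\int_{\R^n}(\vf-s)_+W.
$$
Summing~\eqref{big} over $R=2^k$ shows that $F(0)\le C$. On the ball
in~\eqref{small} we have $R-2r\le1+|y|\le R$. Hence $\sup W/\inf W$ is at most
$\theta(s)=(1-2\eta(s))^{-n-1}$ on each ball $B_x$, and~\eqref{touch} gives
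$$
\int_{B_x}(\vf-s)_+W\le\theta(s)\kappa(s)\int_{B_x}W,\qquad x\in\Omega.
$$
Integrate this against $\nu$ and use~\eqref{dec}. Outside $\Omega$ use the bound
$(\vf-s)_+\le\kappa(s)$ from~\eqref{touch}. Since $\vf>s$ a.e. on $\Omega$, we
obtain
$$
F(s)\le\theta(s)\kappa(s)\int_{\{\vf>s\}}W=-\theta(s)\kappa(s)F'(s)
$$
for almost all $s\ge s_0$. As $1/\theta\ge1-2(n+1)\eta$, the second condition
in~\eqref{eta} yields
$$
F(s)\le C\exp\Big(-\int_0^s\frac{dt}{\kappa(t)}\Big),\qquad s\ge0.
$$
The right-hand side is $Ce^{-s}$ in case (a) and $C(1+s)^{-1/(c-1)}$ in case (b).
Finally, $W\ge2^{-n-1}$ on $B$, so
$$
|\{y\in B\colon\vf(y)\ge s+\kappa(s)\}|\le2^{n+1}\frac{F(s)}{\kappa(s)}.
$$
This proves (a), because $-1\le\vf-\av\vf B\le\vf$ a.e. on $B$. In case (b) the
set on the left is $\{y\in B\colon w(y)\ge c(1+s)\}$, and the bound is
$C(1+s)^{-c/(c-1)}$. Since $\av wB\ge1$, this proves (b). The reverse H\"older
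inequality for $r<c/(c-1)$ follows by integration.
\end{proof}

\subsection{Test functions}
One map will transplant all the one-dimensional extremizers to $\R^n$. The idea
is to place small copies of a configuration in pieces that shrink towards the
boundary. It is the homogenization used by Stolyarov and Zatitskiy~\cite{StZ} to
pass from an interval to the circle.

Fix $0<a<1$ and $\gamma>0$, and put $A=(1+2\gamma)^n$. Let $E_0$ be either the
cube $(0,1)^n$ or its periodization. Given the open set $E_j$, let $\mathcal W_j$
be the family of maximal half-open dyadic cubes $Q$ such that
$$
\diam Q\le\gamma\dist(Q,\R^n\setminus E_j).
$$
These cubes partition $E_j$. In each of them take the concentric open cube of
measure $a|Q|$, and let $E_{j+1}$ be the union of the smaller cubes. If $E_0$ is
periodic, so are all the $E_j$.

Every cube of $\mathcal W_{j+1}$ lies in one cube of $\mathcal W_j$. By
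induction, $|Q\cap E_k|=a^{k-j}|Q|$ for $Q\in\mathcal W_j$ and $k\ge j$. In
particular, $|E_k|=a^k$.

Suppose that a ball $B=B(x,r)$ contains a point outside $E_j$. Each cube of
$\mathcal W_j$ that meets $B$ has diameter at most $2\gamma r$, so it lies in
$\widetilde B=B(x,(1+2\gamma)r)$. Summing over these cubes, we get
\begin{equation}\label{density}
|B\cap E_k|\le a^{k-j}|\widetilde B\cap E_j|\le Aa^{k-j}|B|,\qquad k\ge j.
\end{equation}
The bound $|B\cap E_k|\le Aa^{k-j}|B|$ is trivially true for $k<j$ as well.

\begin{lemma}\label{map}
For every $\delta>0$ there is a measure-preserving map $\tau\colon\T^n\to(0,1)$
with the following property. If $B$ is a ball and $T$ is the essential supremum
of $\tau$ on $B$, then for every nonincreasing function $h\ge0$ on $(0,1)$,
\begin{equation}\label{tau}
\av{h\circ\tau}B\le\frac{1+\delta}T\int_0^1h.
\end{equation}
\end{lemma}

\begin{proof}
Choose $a$ and $\gamma$ with $Aa^{-2}\le1+\delta$, and use the periodic sets
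$E_j$. The sets $E_{j-1}\setminus E_j$, $j\ge1$, cover $\T^n$ up to a null set.
On each of them let $\tau$ be any measure-preserving map to $(a^j,a^{j-1})$.

Let $y\in B\cap(E_{j-1}\setminus E_j)$ and $a^{k+1}<t\le a^k$. The set
$\{\tau<t\}$ lies in $E_k$ up to a null set. So~\eqref{density} gives
$$
\frac{|B\cap\{\tau<t\}|}{|B|}\le Aa^{k-j}\le Aa^{-2}\frac t{\tau(y)}.
$$
Letting $\tau(y)$ approach $T$, we obtain~\eqref{tau} for $h=\one_{(0,t)}$. A
general $h$ agrees almost everywhere with a positive mixture of these functions.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{tTrans}]
Let $g$ be nonincreasing on $(0,1)$ with $\|g\|_{\BLO_p(0,1)}=\ve<\infty$. The
function $\vf=g\circ\tau$ has the same distribution as $g$. Given a ball $B$,
take $T$ from Lemma~\ref{map} and put $s=\inf_{(0,T)}g$. Since $\tau<T$ a.e. on
$B$, we have $\inf_B\vf\ge s$. The function $h=(g-s)_+^p$ is nonincreasing and
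vanishes on $(T,1)$. Hence
$$
\av{(\vf-\inf_B\vf)^p}B\le\av{h\circ\tau}B
\le\frac{1+\delta}T\int_0^T(g-s)^p\le(1+\delta)\ve^p.
$$
If instead $[g]_{A_1(0,1)}=c$ and $w=g\circ\tau$, the same computation with $p=1$
gives $\av wB-s\le(1+\delta)(c-1)s$. So $[w]_{A_1}\le1+(1+\delta)(c-1)$. It
remains to let $\delta\to0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{tBel}]
Let $x_2=0$. If $m=0$, the only test function is zero, and~\eqref{Bel} is clear.
Let $m>0$. By Theorem~\ref{tTrans}, any nonincreasing function $g$ on $(0,1)$
with mean $m$, infimum $0$, and $\|g\|_{\BLO(0,1)}<\ve$ has the distribution of
some $\vf\in S_\ve(x)$.

If $L<\ve$, take $\max\{m,L\}<\ell<\ve$ and $g=\ell\,\one_{(0,m/\ell)}$. This
gives $\Bel_n\ge m/\ell$, and we let $\ell$ decrease to $\max\{m,L\}$.

If $L\ge\ve$, take $m<\ell<\ve$, put $t_2=m/\ell$ and $t_1=t_2e^{1-L/\ell}$, and
let
$$
g(t)=
\begin{cases}
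L,&0<t<t_1,\\
\ell\log(t_2/t),&t_1\le t<t_2,\\
0,&t_2\le t<1.
\end{cases}
$$
The integral $\int_0^t(g-g(t))$ equals $0$, $\ell t$, and $\ell t_2=m$ on these
three intervals respectively. So $g$ has mean $m$ and norm $\ell$. Therefore
$\Bel_n\ge t_1$, and we let $\ell$ increase to $\ve$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{tLoc}]
Let $B$ contain a period cube. On $(0,1)$ the function $\log(1/t)$ has $\BLO$
norm $1$. By Theorem~\ref{tTrans}, for each $0<\ell<\ve$ there is a periodic
$\vf$ with $\|\vf\|_{\BLO}\le\ve$ and $|\{\vf>\lambda\}|=e^{-\lambda/\ell}$ for
all $\lambda>0$. So the exponent in (a) cannot be increased.

Similarly, $[t^{-\beta}]_{A_1(0,1)}=1/(1-\beta)$. For each $0<\beta<(c-1)/c$ we
obtain a periodic weight with $[w]_{A_1}\le c$ and $w^*(t)=t^{-\beta}$. So the
exponent in (b) cannot be increased. As $\beta\to(c-1)/c$, the averages $\av wB$
stay bounded, while $\av{w^r}B\to\infty$ for every $r\ge c/(c-1)$.
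\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{tMax}]
Now start from $E_0=(0,1)^n$, and let $f=\one_{E_k}$. By~\eqref{density}, we have
$Mf\le Aa^{k-j}$ on $E_{j-1}\setminus E_j$ for $1\le j\le k$, and
$Mf\le Aa^kM\one_{E_0}$ outside $E_0$. Hence
$$
\frac{\|Mf\|_p^p}{\|f\|_p^p}
\le1+\frac{A^p}a\cdot\frac{1-a}{1-a^{p-1}}+A^pa^{k(p-1)}\|M\one_{E_0}\|_p^p .
$$
Let $k\to\infty$, then $\gamma\to0$ and $a\to1$. The right-hand side tends to
$p/(p-1)$, so the second inequality in~\eqref{max} is sharp. A smaller constant
in the first inequality would improve the second, so the first is sharp too.
\end{proof}

\section{How the decomposition can be found, and what remains open}

This section is informal, and nothing in it is used above.

Suppose that the complement of $\Omega$ is a discrete set. For a point $q$ of
this set and a unit vector $e$, inflate the ball $B(q+te,t)$ until it meets a
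second point of the set. Choose $e$ uniformly on the sphere and sum over $q$.
The resulting measure on balls is $\nu$. It is carried by the walls of the
Voronoi diagram, and each wall receives the normalized solid angles under which
it is seen from its two sites.

Now insert a new site $y$, as in Sibson's construction of natural neighbour
coordinates~\cite{Si}. Its Voronoi cell is the set $V$ from the proof of
Theorem~\ref{tDec}. A ball inflated from $q$ covers $y$ exactly when its center
passes through the wall between $q$ and $y$. Reflection in this wall exchanges
$q$ and $y$, so the wall subtends the same solid angle at both points. The
angles seen from $y$ add up to the full sphere, and this is~\eqref{dec}.
Formulas~\eqref{flux1} and~\eqref{flux2} express the same symmetry for an
arbitrary open set.

The identity~\eqref{dec} holds at every point, so it can be integrated against
any measure. In particular, the proofs of Lemma~\ref{sun} and of the
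inequalities~\eqref{rearr} are unchanged if Lebesgue measure is replaced by a
probability measure on $\T^n$ with positive density. No doubling condition is
needed.

Two questions remain. The first concerns cubes. The reflection argument uses the
Euclidean structure, and we do not know whether an identity like~\eqref{dec}
holds for them. The construction of test functions does work for cubes, so their
exponents cannot be larger than those found here.

The second concerns $\BMO$. On the balls $B_x$, Lemma~\ref{sun} bounds the
averages from above, which is all that the conditions~\eqref{classes} require.
The rising sun lemma gives intervals on which the averages are exactly equal to
a prescribed level, and the one-dimensional rearrangement theorem for $\BMO$
uses this equality. We do not know whether Theorem~\ref{tDec} has a version with
that property, or whether the Bellman function of~\cite{VV} is the same for
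balls on $\T^n$ as for an interval.

\end{document}
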